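# LEAST FAVORABLE SINGULARITIES IN FACTOR ANALYSIS

Claude

*Autonomous unpublished manuscript*

The likelihood ratio test of the factor analysis model with $m$ variables and $\ell$ factors is commonly referred to a chi-square distribution with $\binom{m-\ell}{2}-\ell$ degrees of freedom. This approximation fails at and near singularities. We show that, for all $1\le\ell\le m-2$, adding $\ell$ degrees of freedom gives a test that is asymptotically valid uniformly over the entire model, and that no smaller critical value has this property. More precisely, the largest null tail probability differs from the tail probability of a chi-square distribution with $\binom{m-\ell}{2}$ degrees of freedom by $O(n^{-1/2}\log^{3/2}n)$. A noncentral version covers hypotheses of close fit. The proof bounds the Laplacian of the minimized discrepancy function and applies the maximum principle for the heat equation. We also determine the tangent cone, and hence the limiting distribution, at every point of the two-factor model and at generic points of overfactoring.

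*AMS subject classifications.* 62H25, 62H15, 62F05.
*Key words and phrases.* Factor analysis, least favorable distribution, maximum principle, tangent cone, uniform asymptotics.

**1. Introduction.** Suppose that $n\ge m$ independent observations are drawn from $\mathcal N_m(0,\Sigma)$. The factor analysis model with $\ell$ factors restricts $\Sigma$ to the set

$$F_{m,\ell}=\{\Delta+\Gamma\Gamma^t\mid \Delta\succ0\text{ diagonal},\ \Gamma\in\mathbb R^{m\times\ell}\}.$$

We assume that $1\le\ell\le m-2$ and study the likelihood ratio statistic $\lambda_n$ for

$$H_0:\Sigma\in F_{m,\ell}\quad\text{vs.}\quad H_1:\Sigma\notin F_{m,\ell}.\tag{1.1}$$

Put

$$d=\binom{m-\ell}{2},\qquad c=d-\ell.$$

If $c>0$, then $c$ is the codimension of the model, and $\lambda_n$ converges to $\chi^2_c$ at generic points of $F_{m,\ell}$ [1].

Other limits arise at singularities. Drton [9] showed that Chernoff's theorem [6] applies to semi-algebraic hypotheses, and in his Theorem 6.1 he found all limiting distributions of $\lambda_n$ for $\ell=1$. He also pointed out that the convergence is not uniform, and he left open the tangent cones for more than one factor, even for $F_{5,2}$. Fitting too many factors has been studied by simulation [11] and, for one versus two factors, by means of tangent cones [5].

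Limits at fixed parameters do not determine the size of a test, even when all of them are known.

EXAMPLE 1.1 (Thin cone). For the mean $\mu$ of $\mathcal N_k(\mu,I)$, consider the hypothesis $\mu_k(\mu_1^2+\dots+\mu_{k-1}^2-\delta^2\mu_k^2)=0$. It is the union of a hyperplane and a circular cone. Every tangent cone contains a hyperplane, so every limit at a fixed $\mu$ is stochastically bounded by $\chi^2_1$. Now take $\mu$ on the circular cone with $\mu_k=(n\delta)^{-1/2}$. The distribution of the likelihood ratio statistic is then free of $n$, and it tends to $\chi^2_{k-1}$ as $\delta\to0$.

Several authors have addressed this lack of uniformity. The bootstrap does not in general repair it [10]. Approximations that depend on the distance to a singularity are developed for trinomial models in [13]. Other test statistics are used in [14] and, for weakly identified models with one or two factors, in [8]. Andrews and Mikusheva [2] bound minimum distance statistics in terms of the maximal curvature of the hypothesis, but curvature is unbounded near singularities such as those of $F_{m,\ell}$. Concordet [7] finds least favorable distributions for testing the rank of a positive semidefinite matrix, assuming isotropy or corank one. To our knowledge, the asymptotic size of the likelihood ratio test of (1.1) has not been determined, even for $\ell=1$.

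Our main result, Theorem 5.1, determines it for all $m$ and $\ell$:

$$\sup_{t\ge0}\Big|\sup_{\Sigma\in F_{m,\ell}}P_\Sigma(\lambda_n>t)-P(\chi^2_d>t)\Big|\le C_m\frac{(\log n)^{3/2}}{\sqrt n}.\tag{1.2}$$

No condition is placed on identifiability, on the strength of the factors, or on how close the unique variances are to zero.

EXAMPLE 1.2 (Five variables, two factors). Here $c=1$ and $d=3$. The usual 5% test rejects if $\lambda_n>3.84$. By (1.2), its size tends to $0.279$. The smallest critical value with asymptotic size 5% is $7.81$.

Section 2 derives $\chi^2$-bounds from bounds on a Laplacian, and Section 3 proves such a bound for factor analysis. Section 4 computes tangent cones for several factors. Section 5 contains the resulting distribution theory, namely (1.2) and the extension of [9], Theorem 6.1, to two factors. Section 6 lists some remaining questions.

**2. Likelihood ratio statistics and Laplacian bounds.** We equip spaces of symmetric matrices with the inner product $\langle A,B\rangle=\frac12\operatorname{tr}(AB)$ and its norm $|\cdot|$. Gradients, the Laplacian $\operatorname{Lap}$ and the standard normal symmetric $m\times m$-matrix $Z$ refer to this inner product. The Frobenius norm is $\|\cdot\|$. In Sections 2, 3 and 5, constants in $O(\cdot)$ depend only on $m$.

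2.1. *The discrepancy function.* For positive definite $S$ and $\Sigma$, let

$$D(S,\Sigma)=\operatorname{tr}(\Sigma^{-1}S)-\log\det(\Sigma^{-1}S)-m,\qquad f(S)=\inf_{\Sigma\in F_{m,\ell}}D(S,\Sigma).$$

Then $\lambda_n=nf(S_n)$, where $S_n$ is the sample covariance matrix. If $N=\Sigma^{-1/2}S\Sigma^{-1/2}-I$ has eigenvalues $\nu_j$, then $D=\sum_j[\nu_j-\log(1+\nu_j)]$. Hence

$$D=|N|^2(1+O(|N|))\ \text{ as }N\to0,\qquad |N|=O(D^{1/2})\ \text{ if }D\le1.\tag{2.1}$$

A *decomposition* of a positive definite matrix $\Sigma$ is a pair $(\Delta,L)$ of positive semidefinite matrices with $\Sigma=\Delta+L$, $\Delta$ diagonal and $\operatorname{rank}L\le\ell$. The matrices that have a decomposition form the closure $\bar F$ of $F_{m,\ell}$ in the positive definite cone. For invertible $A$, define

$$F^A=A\bar FA^t,\qquad f_A(S)=\min_{\Sigma\in F^A}D(S,\Sigma)=f(A^{-1}SA^{-t}).$$

The minimum is attained because $D(S,\cdot)$ has compact sublevel sets. The function $f_A$ is continuous because $f_A+\log\det$ is finite and concave. If $\Sigma_0$ is the true covariance matrix and $A=\Sigma_0^{-1/2}$, then

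$$\lambda_n=nf_A(I+Z_n/\sqrt n),\qquad Z_n=\sqrt n(AS_nA-I),\tag{2.2}$$

and the distribution of $Z_n$ does not depend on $\Sigma_0$.

LEMMA 2.1. *There is $\rho_0>0$, depending only on $m$, with the following property. If $\rho\le\rho_0$, $f_A(I)\le\rho^2$ and $|S-I|\le\rho$, then every minimizer $\hat\Sigma$ of $D(S,\cdot)$ on $F^A$ satisfies*

$$|\hat\Sigma-I|=O(\rho),\qquad f_A(S)=|S-\hat\Sigma|^2(1+O(\rho)).$$

PROOF. By (2.1), a minimizer $\Sigma'$ of $D(I,\cdot)$ has $|\Sigma'-I|=O(\rho)$. Thus $D(S,\hat\Sigma)\le D(S,\Sigma')=O(\rho^2)$, and both claims follow from (2.1). □

LEMMA 2.2. *Let $\omega_n=n^{-1/2}(\log n)^{3/2}$. There is $a_m\ge2$ such that $r_n=a_m\sqrt{\log n}$ satisfies $P(|Z_n|>r_n)+P(|Z|>r_n)=O(1/n)$. The total variation distance between the distributions of $Z_n$ and $Z$ is $O(\omega_n)$.*

PROOF. The first claim follows from Bernstein's inequality, applied to each entry. The density of $Z_n$ is proportional to

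$$\det(I+z/\sqrt n)^{(n-m-1)/2}\exp(-\sqrt n\operatorname{tr}(z)/2).$$

For $|z|\le r_n$ and large $n$, this equals $\exp(-|z|^2/2+O(\omega_n))$. Integration over that ball shows that the normalizing constant is the Gaussian one times $1+O(\omega_n)$. □

2.2. *Comparison with a chi-square distribution.* An *upper support function* for $g$ at $z$ is a $C^2$-function $\varphi$ with $\varphi\ge g$ near $z$ and $\varphi(z)=g(z)$. The use of such functions in maximum principles is due to Calabi [4]. Controlling the distance from a Brownian motion to a set through its Laplacian is a familiar method in stochastic geometry; see [15]. Klartag [12] obtains a related comparison for complex analytic sets by a different method. We need a version that allows for errors and for nonsmooth functions.

Let $\xi\sim\mathcal N_d(0,I)$, and write $\chi^2_d(\nu)$ for $|a+\xi|^2$ with $|a|^2=\nu$. We will use that

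$$\text{the density of }|a+\xi|\text{ is at most }d.\tag{2.3}$$

Indeed, this density is the Gaussian surface measure of a sphere. The absolute values of the $d$ coordinates of the unit normal sum to at least one. Projection onto a coordinate hyperplane shows that each has Gaussian surface integral at most $2/\sqrt{2\pi}$.

THEOREM 2.3. *Let $0<\eta\le1$, and let $g\ge0$ be continuous on the ball $\{|z|\le r\}\subset\mathbb R^k$. Suppose that at every interior point $z$ there is an upper support function $\varphi$ with*

$$\operatorname{Lap}\varphi(z)\le2d+\eta,\qquad\big||\nabla\varphi(z)|^2-4g(z)\big|\le\eta g(z).$$

*If $Z$ is standard normal in $\mathbb R^k$, then for all $t\ge0$,*

$$P(|Z|\le r,\ g(Z)>t)\le P\big(\chi^2_d(g(0))>t\big)+4d\eta+\eta\log(1+\eta^{-3})+2^{k/2}e^{-r^2/4}.$$

PROOF. Put $\tau=\eta^3$ and define $u(s,x)$ on $[0,1]\times[0,\infty)$ by

$$u(s,|a|^2)=P\big(|a+\sqrt{s+\tau}\,\xi|>\sqrt t-\eta\big).$$

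The Poisson mixture representation of the noncentral $\chi^2$-distribution shows that $u$ is smooth and nondecreasing in $x$. The heat equation in $a$ reads $u_s=d\,u_x+2xu_{xx}$.

Let $U(y)=u(s,y^2)$. Differentiating the Gaussian kernel gives $|U''|\le E(\xi_1^2-1)_+/(s+\tau)\le1/(s+\tau)$. Since $U'(0)=0$, $2u_x=U'(y)/y$ and $4xu_{xx}=U''-2u_x$, we obtain

$$0\le u_x\le\frac1{2(s+\tau)},\qquad x|u_{xx}|\le\frac1{2(s+\tau)}.\tag{2.4}$$

Extend $u(0,g(z))$ to a continuous function $h_0:\mathbb R^k\to[0,1]$. The functions

$$h(s,z)=Eh_0(z+\sqrt sZ),\qquad\beta(s,z)=E\exp\{(|z+\sqrt sZ|^2-r^2)/4\}$$

are annihilated by $\mathcal L=\partial_s-\frac12\operatorname{Lap}$ for $0<s\le1$. We claim that

$$\Psi(s,z)=h(s,z)-u(s,g(z))-\beta(s,z)-\eta\log(1+s/\tau)\le0$$

for $0\le s\le1$ and $|z|\le r$. This is clear for $s=0$. It also holds for $|z|=r$, where $\beta\ge1$ by Jensen's inequality.

Suppose that $\Psi$ has a positive maximum at $(s,z)$, so that $s>0$ and $|z|<r$. Replace $g$ by its support function $\varphi$ at $z$. The resulting function $\tilde\Psi$ is at most $\Psi$ near $(s,z)$ and agrees with it at $(s,z)$. It therefore has a local maximum there, and $\mathcal L\tilde\Psi(s,z)\ge0$. On the other hand, (2.4) gives

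$$\mathcal L[u(s,\varphi)]=u_x\big(d-\tfrac12\operatorname{Lap}\varphi\big)+\tfrac12u_{xx}\big(4g-|\nabla\varphi|^2\big)\ge-\frac{\eta}{2(s+\tau)}$$

at this point. Hence $\mathcal L\tilde\Psi(s,z)\le-\eta/[2(s+\tau)]<0$. This contradiction proves the claim.

At $(s,z)=(1,0)$ the claim states that

$$Eh_0(Z)\le u(1,g(0))+2^{k/2}e^{-r^2/4}+\eta\log(1+\eta^{-3}).$$

By Markov's inequality, $P(\sqrt\tau|\xi|>\eta)\le d\eta$. It follows that $h_0\ge1-d\eta$ wherever $g>t$. Moreover, $\sqrt{1+\tau}\,\xi$ is distributed as $\xi+\sqrt\tau\xi'$ for an independent copy $\xi'$. Together with (2.3), this gives $u(1,g(0))\le P(\chi^2_d(g(0))>t)+3d\eta$. The theorem follows. □

**3. Curvature of the factor analysis model.** Throughout this section $q=m-\ell$, so that $d=\binom q2$.

3.1. *A bound on the Laplacian.* We construct a support function by prescribing how the fitted matrix responds to a perturbation of the data. A weak factor produces arbitrarily large second-order terms in this response. The response is chosen so that their contribution to the Laplacian cancels exactly.

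LEMMA 3.1. *Suppose that $I$ minimizes $D(I+N,\cdot)$ on $F^A$. Then there is a smooth map $G$ from a neighborhood of the zero symmetric matrix into $F^A$ with*

$$G(H)=I+K(H)+Q(H)+o(|H|^2),$$

*where $K$ is linear, $Q$ is homogeneous quadratic, and*

$$E\operatorname{tr}(NQ(Z))=0,\qquad E|Z-K(Z)|^2\le d.$$

PROOF. *Step 1: the likelihood equations.* Take a decomposition $(\Delta,L')$ of $A^{-1}A^{-t}$. Moving the terms $\delta_{ii}e_ie_i^t$ from $\Delta$ to $L'$ one at a time raises the rank of $L'$ by at most one per step and ends at rank $m$. We may therefore assume that $\operatorname{rank}L'=\ell$. With $L=AL'A^t$ and $b_i=\delta_{ii}^{1/2}Ae_i$,

$$I=L+\sum_{i=1}^mb_ib_i^t.\tag{3.1}$$

We remain in $F^A$ if we rescale $b_ib_i^t$ slightly, or if we replace $L$ by $(I+sE)L(I+sE)^t$ for any square matrix $E$ and small $|s|$. The differential of $D(I+N,\cdot)$ at $I$ is $H\mapsto-\operatorname{tr}(NH)$. Minimality thus gives $b_i^tNb_i=0$ and $LN=0$. By (3.1), $\operatorname{tr}N=0$.

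Choose an orthonormal basis adapted to the range and the kernel of $L$. This does not change the distribution of $Z$. In blocks of sizes $\ell$ and $q$,

$$L=\begin{pmatrix}\Lambda&0\\0&0\end{pmatrix},\quad N=\begin{pmatrix}0&0\\0&N_{22}\end{pmatrix},\quad b_i=\begin{pmatrix}u_i\\v_i\end{pmatrix},\quad H=\begin{pmatrix}H_{11}&H_{21}^t\\H_{21}&H_{22}\end{pmatrix}.$$

Here $\Lambda\succ0$, $\operatorname{tr}N_{22}=0$ and $\sum_iv_iv_i^t=I_q$. We equip $\mathbb R^{q\times\ell}$ with the Frobenius norm, so that $|H|^2=|H_{11}|^2+\|H_{21}\|^2+|H_{22}|^2$.

*Step 2: moving the unique variances.* Let $x_i=v_i^tH_{22}v_i/\|v_i\|^2$, with $x_i=0$ if $v_i=0$, and put $X=\sum_ix_ib_ib_i^t$. The lower blocks of $X$ are linear functions of $H_{22}$:

$$X_{22}=\mathcal TH_{22}=\sum_ix_iv_iv_i^t,\qquad X_{21}=\mathcal RH_{22}=\sum_ix_iv_iu_i^t.$$

The operator $\mathcal T$ is the sum of the orthogonal projections onto the matrices $v_iv_i^t$, weighted by $\|v_i\|^2$. It is therefore self-adjoint, and

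$$\operatorname{tr}\mathcal T=\sum_i\|v_i\|^2=q.$$

Let $B$ and $V$ be the matrices with columns $b_i$ and $v_i$. By (3.1), $B$ has operator norm at most one. Since $(X_{21},X_{22})=V\operatorname{diag}(x)B^t$,

$$\|\mathcal RH_{22}\|^2+2|\mathcal TH_{22}|^2\le\|V\operatorname{diag}(x)\|^2=\sum_ix_i^2\|v_i\|^2=2\langle H_{22},\mathcal TH_{22}\rangle.$$

In other words,

$$\mathcal R^*\mathcal R\preceq2(\mathcal T-\mathcal T^2)\preceq\tfrac12\operatorname{Id}.\tag{3.2}$$

In particular, $\gamma:=\operatorname{tr}(\mathcal T-\mathcal T^2)=q-\operatorname{tr}\mathcal T^2$ is nonnegative.

*Step 3: moving the factors.* Define

$$Y=H_{21}-\mathcal RH_{22},\qquad W=(\operatorname{Id}+\mathcal R\mathcal R^*)^{-1/2}Y,\qquad\Lambda_H=\Lambda+H_{11}-X_{11},$$

and

$$G(H)=\sum_i(1+x_i)b_ib_i^t+\begin{pmatrix}\Lambda_H&W^t\\W&W\Lambda_H^{-1}W^t\end{pmatrix}.$$

For small $H$, the last matrix is positive semidefinite of rank $\ell$, and $G(H)\in F^A$. The linear and quadratic terms of $G$ are given by

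$$H-K(H)=\begin{pmatrix}0&(Y-W)^t\\Y-W&H_{22}-\mathcal TH_{22}\end{pmatrix},\qquad Q(H)=\begin{pmatrix}0&0\\0&W\Lambda^{-1}W^t\end{pmatrix}.$$

Now let $H=Z$. The blocks $Z_{21}$ and $Z_{22}$ are independent and standard normal. So $Y$ has covariance operator $\operatorname{Id}+\mathcal R\mathcal R^*$, and $W$ has independent $\mathcal N(0,1)$ entries. Consequently,

$$E\operatorname{tr}(NQ(Z))=\operatorname{tr}(\Lambda^{-1})\operatorname{tr}(N_{22})=0.$$

By (3.2), the eigenvalues $\kappa_j$ of $\mathcal R\mathcal R^*$ lie in $[0,\frac12]$ and sum to at most $2\gamma$. Therefore,

$$E\|Y-W\|^2=\sum_j\big(\sqrt{1+\kappa_j}-1\big)^2\le\sum_j\frac{\kappa_j^2}4\le\frac\gamma4.$$

Finally,

$$E|Z_{22}-\mathcal TZ_{22}|^2=\binom{q+1}2-2q+\operatorname{tr}\mathcal T^2=d-\gamma.$$

Adding the last two displays gives $E|Z-K(Z)|^2\le d$. □

PROPOSITION 3.2. *Under the assumptions of Lemma 2.1, $f_A$ has an upper support function $\varphi$ at $S$ with*

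$$\operatorname{Lap}\varphi(S)\le2d+O(\rho),\qquad|\nabla\varphi(S)|^2=4f_A(S)(1+O(\rho)).$$

PROOF. Let $\hat\Sigma$ be a minimizer and $N=\hat\Sigma^{-1/2}S\hat\Sigma^{-1/2}-I$. For symmetric $H$, put $H'=\hat\Sigma^{-1/2}H\hat\Sigma^{-1/2}$. By Lemma 2.1, $|N|=O(\rho)$ and $|H'-H|=O(\rho|H|)$. Apply Lemma 3.1 with $\hat\Sigma^{-1/2}A$ in place of $A$, and set

$$\varphi(S+H)=D\big(S+H,\hat\Sigma^{1/2}G(H)\hat\Sigma^{1/2}\big)=D(I+N+H',G(H)).$$

This is an upper support function because $\hat\Sigma^{1/2}G(H)\hat\Sigma^{1/2}\in F^A$. With $K=K(H)$ and $Q=Q(H)$, the quadratic term of its Taylor expansion is

$$\tfrac12\operatorname{tr}\big[((I+N)^{-1}H')^2\big]-\operatorname{tr}(KH')+\tfrac12\operatorname{tr}(K^2)+\operatorname{tr}(NK^2)-\operatorname{tr}(NQ).$$

This equals

$$|H-K|^2-\operatorname{tr}(NQ)+O(\rho)(|H|^2+|K|^2).$$

The Laplacian is twice the expectation of the quadratic term at $H=Z$. Since $E|K(Z)|^2\le2E|Z|^2+2d$, Lemma 3.1 gives the first claim.

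By minimality of $\hat\Sigma$, the second argument of $D$ does not contribute to the gradient. Thus

$$\nabla\varphi(S)=2(\hat\Sigma^{-1}-S^{-1})=2\hat\Sigma^{-1}(S-\hat\Sigma)S^{-1},$$

and the second claim follows from Lemma 2.1. □

3.2. *Points at which the model is nearly flat.* Let $w=(e_1+\dots+e_{\ell+1})/\sqrt{\ell+1}$. Let $\mathcal B=\{w,e_{\ell+2},\dots,e_m\}$, and let $U$ be the $\ell$-dimensional orthogonal complement of these $q$ vectors. For $0<\varepsilon<1$, define

$$\Sigma_\varepsilon=I-(1-\varepsilon)ww^t,\qquad A_\varepsilon=\Sigma_\varepsilon^{-1/2}.$$

The matrix $\Sigma_\varepsilon$ is the sum of $\operatorname{diag}(\varepsilon I_{\ell+1},I_{q-1})$ and $1-\varepsilon$ times the projection onto $U$. Hence $\Sigma_\varepsilon\in F_{m,\ell}$. The $d$ matrices $ab^t+ba^t$ with distinct $a,b\in\mathcal B$ are orthonormal. Let $\Pi$ be the orthogonal projection onto their span.

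LEMMA 3.3. *If $\varepsilon$ and $|H|$ are small enough in terms of $m$, and $I+H\in F^{A_\varepsilon}$, then $|\Pi H|=O\big(|H|(|H|+\sqrt\varepsilon)\big)$.*

PROOF. Write $I+H=\Delta'+L'$, where $\Delta'=A_\varepsilon\Delta A_\varepsilon$ with $\Delta\succeq0$ diagonal, and $L'\succeq0$ has rank at most $\ell$. From $w^t\Delta w/\varepsilon\le1+w^tHw$ we get $\delta_{ii}=O(\varepsilon)$ for $i\le\ell+1$.

In the splitting $U\oplus\operatorname{span}\mathcal B$, it follows that $\Delta'_{UU}=O(\varepsilon)$ and $\Delta'_{Uw}=O(\sqrt\varepsilon)$. Moreover, $\Delta'_{Ub}=0$ for $b\in\mathcal B\setminus\{w\}$, and $\Delta'_{ab}=0$ for distinct $a,b\in\mathcal B$. In particular, $L'_{UU}\succeq\frac12I$, and the Schur complement of this block in $L'$ vanishes. For distinct $a,b\in\mathcal B$, labeled so that $b\ne w$, we obtain

$$H_{ab}=L'_{ab}=L'_{aU}(L'_{UU})^{-1}L'_{Ub}=O\big((|H|+\sqrt\varepsilon)|H|\big).\qquad\square$$

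**4. Tangent cones with several factors.** The tangent cone $T(\Sigma)$ at $\Sigma\in F_{m,\ell}$ consists of the limits of $(\Sigma_n-\Sigma)/t_n$ with $\Sigma_n\in F_{m,\ell}$ and $t_n\downarrow0$. It is closed, and it does not change if $F_{m,\ell}$ is replaced by $\bar F$.

For a decomposition $(\Delta,L)$ of $\Sigma$ with $p=\operatorname{rank}L$, let $\mathcal C(\Delta,L)$ be the cone of symmetric matrices $X+K$ such that:

(a) $X$ is diagonal, with $x_{ii}\ge0$ whenever $\delta_{ii}=0$;

(b) the quadratic form $K$, restricted to $\ker L$, is positive semidefinite of rank at most $\ell-p$.

Condition (b) describes the known tangent cone to the positive semidefinite matrices of rank at most $\ell$; see, for example, [7], Theorem 3.1.

THEOREM 4.1. (i) *If $\ell\le2$, then for every $\Sigma\in F_{m,\ell}$ the cone $T(\Sigma)$ is the closure of the union of the cones $\mathcal C(\Delta,L)$ over all decompositions of $\Sigma$.*

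(ii) *Let $\ell$ be arbitrary, $p\le\ell$ and $m\ge\ell+p+1$. Suppose that $\Sigma=\Delta+\Gamma\Gamma^t$, where $\Delta\succ0$ is diagonal and any $p$ rows of $\Gamma\in\mathbb R^{m\times p}$ are linearly independent. Then $T(\Sigma)$ is the closure of*

$$\mathcal C(\Delta,\Gamma\Gamma^t)=\{X+\Gamma B^t+B\Gamma^t+WW^t\mid X\text{ diagonal},\ B\in\mathbb R^{m\times p},\ W\in\mathbb R^{m\times(\ell-p)}\}.$$

The case $\ell=1$ of (i) and the case $p=0$ of (ii) correspond to results in [9], Section 5. The case $(p,\ell)=(1,2)$ is treated in [5]. The Appendix shows that (i) is false for $\ell=3$.

PROOF. Let $X+K\in\mathcal C(\Delta,L)$. In a basis in which $L=\operatorname{diag}(\Lambda,0)$, add $s^2K_{21}(\Lambda+sK_{11})^{-1}K_{21}^t$ to the lower right block of $L+sK$. For small $s>0$ the result is positive semidefinite of rank at most $\ell$, and $\Delta+sX\succeq0$. Hence $\mathcal C(\Delta,L)\subseteq T(\Sigma)$.

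For the reverse inclusions we introduce coordinates. Given $(\Delta,L)$, the principal submatrix of $L$ indexed by $\{i\mid\delta_{ii}=0\}$ is a principal submatrix of $\Sigma$ and so is invertible. This index set therefore extends to a set $P$ of size $p$ with $M=L_{PP}$ invertible. Let $J$ be the complement of $P$, list $P$ first, and put

$$C=M^{-1}L_{PJ},\qquad\tilde H=(-C^t,I)\,H\,(-C^t,I)^t.$$

The rows of $(-C^t,I)$ form a basis of $\ker L$. Call $z\in\mathbb R^p$ *admissible* if $z_i\le0$ whenever $\delta_{ii}=0$. Let $\operatorname{off}$ be the operation that sets the diagonal of a matrix to zero. The $J$-entries of $X$ in (a) are unconstrained, so $H\in\mathcal C(\Delta,L)$ if and only if

$$\operatorname{off}\big(\tilde H+C^t\operatorname{diag}(z)C-R\big)=0\tag{4.1}$$

for some admissible $z$ and some $R\succeq0$ of rank at most $\ell-p$. If (4.1) holds up to an error, then subtracting this error from $H_{JJ}$ gives an element of $\mathcal C(\Delta,L)$. It thus suffices to satisfy (4.1) with errors tending to zero.

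Let $H\in T(\Sigma)$, and choose decompositions with $\Delta_n+L_n=\Sigma+t_nH+o(t_n)$. The diagonal $y_n$ of $(\Delta-\Delta_n)_{PP}$ is admissible. Suppose that $y_n\to0$. The Schur complement $R_n$ of the $P\times P$-block of $L_n$ is then positive semidefinite of rank at most $\ell-p$. Its off-diagonal part is a smooth function of $L_n$ that does not involve the diagonal entries indexed by $J$. Expanding this function gives

$$\operatorname{off}R_n=\Phi(y_n)+t_n\operatorname{off}\tilde H+o(t_n),\tag{4.2}$$

where

$$\Phi(y)=\operatorname{off}\big(C^t[M-M(M+\operatorname{diag}y)^{-1}M]C\big)=\operatorname{off}\big(C^t\operatorname{diag}(y)C\big)+O(\|y\|^2).$$

(ii) Take $L=\Gamma\Gamma^t$. Along a subsequence, a fixed set $V$ indexes the $\ell+1-p$ diagonal entries of $\Delta-\Delta_n$ that are largest in absolute value. Choose disjoint sets $P$ and $P'$ of size $p$ outside $V$. The submatrix of $L_n=L+(\Delta-\Delta_n)+O(t_n)$ with rows $V\cup P$ and columns $V\cup P'$ has size $\ell+1$ and is singular. Its $P\times P'$-block tends to the invertible matrix $L_{PP'}$. The Schur complement of this block equals $(\Delta-\Delta_n)_{VV}+O(t_n)$ and must be singular.

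It follows that the smallest diagonal entry of $(\Delta-\Delta_n)_{VV}$ in absolute value is $O(t_n)$. By the choice of $V$, $y_n=O(t_n)$. Now (4.2) shows that $z=y_n/t_n$ and $R=R_n/t_n$ satisfy (4.1) up to $o(1)$.

(i) Pass to a subsequence along which $(\Delta_n,L_n)$ converges, and let $(\Delta,L)$ be the limit. Then $y_n\to0$. If $p=0$, take $R=R_n/t_n$. If $p=1$, take the same $R$ and the admissible number $z=My_n/[t_n(M+y_n)]$. In both cases (4.2) gives (4.1) up to $o(1)$.

It remains to treat $p=\ell=2$. Here $R_n=0$, and the formula for the inverse of a $2\times2$-matrix gives

$$\Phi(y)=\frac{y_1E_1+y_2E_2+y_1y_2E_3}{\det(I+M^{-1}\operatorname{diag}y)},\tag{4.3}$$

where $E_i=\operatorname{off}(C^te_ie_i^tC)$ for $i=1,2$ and $E_3=\operatorname{off}(C^tMC)/\det M$. By (4.2),

$$(y_{n1}E_1+y_{n2}E_2+y_{n1}y_{n2}E_3)/t_n\to-\operatorname{off}\tilde H.\tag{4.4}$$

*Case 1: $E_1$ and $E_2$ are linearly independent, or exactly one of them is zero.* Then $y_{n1}y_{n2}=o(|y_{n1}E_1+y_{n2}E_2|)$. So $z=y_n/t_n$ satisfies (4.1) up to $o(1)$.

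*Case 2: $E_2=\alpha E_1\ne0$.* We first show that $E_3=\beta E_1$ for some $\beta$. There are two columns $i\ne j$ of $C$ without zero entries. If all other columns vanish, then $E_1$, $E_2$ and $E_3$ are supported on the pair $\{i,j\}$, and the claim follows. If $h$ is another nonzero column, then $c_{2h}c_{2i}=\alpha c_{1h}c_{1i}$ shows that it has no zero entry. The ratios $s_g=c_{2g}/c_{1g}$ satisfy $s_is_j=s_is_h=s_js_h=\alpha$ and are therefore equal. Thus $C$ has rank one, and again the claim follows.

The vector $z=(y_{n1}(1+\beta y_{n2}),y_{n2})/t_n$ is admissible for large $n$. By (4.4), it satisfies (4.1) up to $o(1)$.

*Case 3: $E_1=E_2=0$.* We change the decomposition. Let $y^*=(y_{n1},0)$ and $M^*=M+\operatorname{diag}y^*$. Let $L^*$ be the positive semidefinite matrix of rank two with $L^*_{PP}=M^*$ and $L^*_{PJ}=L_{PJ}$. Since $\Phi(y^*)=0$, the matrix $\Delta^*=\Sigma-L^*$ is diagonal. Its first diagonal entry is that of $\Delta_n$, its second is that of $\Delta$, and the others are positive for large $n$. Hence $(\Delta^*,L^*)$ is a decomposition of $\Sigma$, and $z=(0,y_{n2}/t_n)$ is admissible for it.

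The matrix $C^*=(M^*)^{-1}MC$ of this decomposition tends to $C$. The derivative of $\Phi$ at $y^*$ in the direction $z$ is $\operatorname{off}(C^{*t}\operatorname{diag}(z)C^*)$. By (4.3) it equals $(1+o(1))y_{n1}y_{n2}E_3/t_n$, which tends to $-\operatorname{off}\tilde H$ by (4.4). So (4.1) holds for $(\Delta^*,L^*)$ up to $o(1)$. □

EXAMPLE 4.2. Let $m\ge5$ and $\Sigma\in F_{m,2}$. Suppose that $\Sigma$ agrees off the diagonal with $\gamma\gamma^t$, except that $\sigma_{12}=\gamma_1\gamma_2+\kappa$ with $\kappa>0$. Assume that $\gamma_3,\dots,\gamma_m\ne0$. For $m=5$, these are singularities of the second type in [9], Appendix B.

In a decomposition, write $L_{ii}=\gamma_i^2+y_i$. For distinct $h,i,j\ge3$, the minor of $L$ with rows $1,h,i$ and columns $2,h,j$ equals $\kappa y_h\gamma_i\gamma_j$. Thus $y_h=0$. Taking the Schur complement of $L_{33}$ then shows that

$$L=\gamma\gamma^t+(\kappa/\eta)v_\eta v_\eta^t,\qquad v_\eta=e_1+\eta e_2,\qquad\frac{\kappa}{\sigma_{11}-\gamma_1^2}\le\eta\le\frac{\sigma_{22}-\gamma_2^2}{\kappa}.$$

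This interval has nonempty interior, on which $\Delta\succ0$. By Theorem 4.1, $T(\Sigma)$ is the closure of the set of matrices

$$X+\gamma a^t+a\gamma^t+v_\eta b^t+bv_\eta^t$$

with $X$ diagonal, $a,b\in\mathbb R^m$ and $\eta$ in the interval.

**5. Likelihood ratio tests in multi-factor analysis.**

5.1. *The least favorable distribution.* We allow the true covariance matrix to have a small discrepancy from the model.

THEOREM 5.1. *Let $1\le\ell\le m-2$, $d=\binom{m-\ell}2$ and $\nu\ge0$. There is a constant $C_{m,\nu}$ such that, for all $n\ge m$ and $t\ge0$,*

$$\Big|\sup_{\Sigma_0\succ0:\ nf(\Sigma_0)\le\nu}P_{\Sigma_0}(\lambda_n>t)-P\big(\chi^2_d(\nu)>t\big)\Big|\le C_{m,\nu}\frac{(\log n)^{3/2}}{\sqrt n}.$$

*For $\nu=0$, the same bound holds with the supremum taken over $F_{m,\ell}$.*

PROOF. Let $r_n$ and $\omega_n$ be as in Lemma 2.2, and put $\rho=r_n/\sqrt n$. We may assume that $n$ is so large that $r_n^2\ge\nu$ and $\rho$ is small in terms of $m$.

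*Upper bound.* Suppose that $nf(\Sigma_0)\le\nu$, and let $A=\Sigma_0^{-1/2}$. Then $f_A(I)=f(\Sigma_0)\le\rho^2$. Define

$$g(z)=nf_A(I+z/\sqrt n),\qquad|z|\le r_n,$$

so that $g(0)\le\nu$. This rescaling preserves Laplacians, and it multiplies both function values and squared gradients by $n$. By Proposition 3.2, $g$ satisfies the assumptions of Theorem 2.3 with $\eta=C_1\rho$, where $C_1$ depends only on $m$. The three error terms in that theorem are $O(\omega_n)$. The noncentral $\chi^2$-distribution is stochastically increasing in its noncentrality, so (2.2) and Lemma 2.2 give

$$P_{\Sigma_0}(\lambda_n>t)\le P(\chi^2_d(\nu)>t)+O(\omega_n).$$

*Lower bound.* In the notation of Section 3.2, take $\varepsilon=1/n$, $A=A_\varepsilon$ and $E_0=we_m^t+e_mw^t$. Let

$$\theta=(1-e^{-\nu/n})^{1/2},\qquad\Sigma_0=A^{-1}(I+\theta E_0)A^{-1}.$$

Then $f(\Sigma_0)\le D(I+\theta E_0,I)=-\log(1-\theta^2)=\nu/n$. If $\nu=0$, then $\Sigma_0=\Sigma_\varepsilon\in F_{m,\ell}$.

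Under $\Sigma_0$, the statistic $\lambda_n$ is distributed as $nf_A(S)$ with

$$S=(I+\theta E_0)^{1/2}(I+Z_n/\sqrt n)(I+\theta E_0)^{1/2}.$$

On the event $|Z_n|\le r_n$,

$$S=I+(\sqrt\nu E_0+Z_n)/\sqrt n+O(\rho^2).$$

Since $f_A(I)=0$, Lemma 2.1 applies with $3\rho$ in place of $\rho$. A minimizer $\hat\Sigma$ thus satisfies $|\hat\Sigma-I|=O(\rho)$. As $\sqrt\varepsilon\le\rho$, Lemma 3.3 gives $|\Pi(\hat\Sigma-I)|=O(\rho^2)$. Therefore,

$$\sqrt{nf_A(S)}\ge\sqrt n\,|\Pi(S-\hat\Sigma)|-O(\sqrt n\rho^2)\ge|\sqrt\nu E_0+\Pi Z_n|-O(\omega_n).$$

The variable $|\sqrt\nu E_0+\Pi Z|^2$ has the $\chi^2_d(\nu)$-distribution. By Lemma 2.2 and (2.3),

$$P_{\Sigma_0}(\lambda_n>t)\ge P(\chi^2_d(\nu)>t)-O(\omega_n).\qquad\square$$

Write $\chi^2_{k,1-\alpha}$ for the $1-\alpha$ quantile of $\chi^2_k$. The case $\nu=0$ gives the following.

COROLLARY 5.2. *Let $0<\alpha<1$. The test of (1.1) that rejects if $\lambda_n>\chi^2_{c+\ell,1-\alpha}$ has size $\alpha+O(\omega_n)$. Every smaller fixed critical value gives asymptotic size greater than $\alpha$. If $c>0$, then the size of the usual test converges to $P(\chi^2_{c+\ell}>\chi^2_{c,1-\alpha})$.*

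Table 1 gives some values. The case $\nu>0$ shows that the same correction is valid and sharp for tests of close fit [3] when the tolerated discrepancy is of order $1/n$.

TABLE 1
*Asymptotic size of the usual test at nominal level 0.05*

| $(m,\ell)$ | (4, 1) | (5, 2) | (6, 2) | (7, 3) | (8, 4) | (9, 5) |
|---|---|---|---|---|---|---|
| Usual degrees of freedom $c$ | 2 | 1 | 4 | 3 | 2 | 1 |
| Corrected degrees of freedom $d$ | 3 | 3 | 6 | 6 | 6 | 6 |
| Asymptotic size | 0.112 | 0.279 | 0.148 | 0.252 | 0.424 | 0.698 |

5.2. *Limits at a fixed covariance matrix.* For $\Sigma_0\in F_{m,\ell}$, Chernoff's theorem in the form of [9], Theorem 2.6 and Remark 3.4, states that

$$\lambda_n\to_d\lambda_\infty(\Sigma_0):=\min_{H\in T(\Sigma_0)}\big|Z-\Sigma_0^{-1/2}H\Sigma_0^{-1/2}\big|^2.\tag{5.1}$$

THEOREM 5.3. *Let $\Sigma_0\in F_{m,\ell}$.*

(i) *If $\ell\le2$, then $\lambda_n$ converges in distribution to*

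$$\inf_{(\Delta,L)}\ \inf_{H\in\mathcal C(\Delta,L)}\big|Z-\Sigma_0^{-1/2}H\Sigma_0^{-1/2}\big|^2,$$

*where $(\Delta,L)$ ranges over the decompositions of $\Sigma_0$.*

(ii) *For arbitrary $\ell$ and $\Sigma_0$ as in Theorem 4.1(ii), the same holds with the single decomposition $(\Delta,\Gamma\Gamma^t)$.*

(iii) *For all $\ell$ and $\Sigma_0$, the limit $\lambda_\infty(\Sigma_0)$ is stochastically bounded by $\chi^2_d$. Moreover, $\lambda_\infty(\Sigma_\varepsilon)\to_d\chi^2_d$ as $\varepsilon\to0$.*

PROOF. Parts (i) and (ii) follow from (5.1) and Theorem 4.1. The bound in (iii) follows from Theorem 5.1.

By Lemma 3.3, every $H$ in the cone $A_\varepsilon T(\Sigma_\varepsilon)A_\varepsilon$ satisfies $|\Pi H|=O(\sqrt\varepsilon|H|)$. A point of a closed cone that is nearest to $Z$ has norm at most $|Z|$. Hence

$$\lambda_\infty(\Sigma_\varepsilon)^{1/2}\ge|\Pi Z|-O(\sqrt\varepsilon|Z|).$$

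Since $|\Pi Z|^2\sim\chi^2_d$, this and the upper bound give the convergence. □

In contrast with Example 1.1, the supremum over the hypothesis and the limit in $n$ can thus be interchanged in factor analysis.

**6. Conclusion.** In the worst case, singularities, weak factors and small unique variances together cost exactly one degree of freedom per factor. The proof needs no description of the singular locus. It may therefore be useful for other hidden variable models, since Theorem 2.3 asks only for a second-order inequality at the fitted point.

Some questions remain. The matrices $\Sigma_\varepsilon$ become ill-conditioned as $\varepsilon\to0$, and smaller critical values may be valid on restricted parameter sets or when chosen from the data. We do not claim that the rate in Theorem 5.1 is optimal, and we have not tracked how its constant depends on $m$. Finally, for $\ell\ge3$ we have found the sharp upper envelope of all limiting distributions, but the individual limits only at the points covered by Theorem 4.1(ii).

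## APPENDIX: A THREE-FACTOR EXAMPLE

We show that Theorem 4.1(i) fails for $F_{6,3}$. Let $C$ be an orthogonal $3\times3$-matrix without zero entries. The space

$$\mathcal V=\{X_1+CX_2C^t\mid X_1,X_2\text{ diagonal}\}$$

has dimension at most five because both summand spaces contain $I$. Choose $M\succ0$ with $M^{-1}\notin\mathcal V$, and let

$$L=(I,C)^tM(I,C),\qquad\Sigma=I_6+L.$$

Consider any decomposition $(\Delta',L')$ of $\Sigma$. The upper right block $MC$ of $L'$ is invertible and $L'\succeq0$. So the upper left block $M+Y$, with $Y$ diagonal, is invertible too. Its Schur complement vanishes, which means that

$$M(M+Y)^{-1}Y=CXC^t$$

for a diagonal matrix $X$. If $Y$ were invertible, then $Y^{-1}+M^{-1}=CX^{-1}C^t$, contrary to the choice of $M$. Thus $Ye_i=0$ for some $i$. Then $XC^te_i=0$, so $X=0$ and $Y=0$. Hence $(I_6,L)$ is the only decomposition of $\Sigma$. The cone $\mathcal C(I_6,L)$ is a linear space and so is closed.

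For small $s$, the set $F_{6,3}$ contains

$$\begin{pmatrix}(1-s)I&0\\0&(1+s)I\end{pmatrix}+\begin{pmatrix}M+sI&MC\\C^tM&C^tM(M+sI)^{-1}MC\end{pmatrix}=\Sigma+s^2H+O(s^3),$$

where $H=\operatorname{diag}(0,C^tM^{-1}C)$. Therefore $H\in T(\Sigma)$. However, (4.1) would force $M^{-1}\in\mathcal V$, so $H\notin\mathcal C(I_6,L)$.

## REFERENCES

[1] ANDERSON, T. W. and RUBIN, H. (1956). Statistical inference in factor analysis. *Proc. Third Berkeley Symp. Math. Statist. Probab.* **5** 111–150.

[2] ANDREWS, I. and MIKUSHEVA, A. (2016). A geometric approach to nonlinear econometric models. *Econometrica* **84** 1249–1264.

[3] BROWNE, M. W. and CUDECK, R. (1992). Alternative ways of assessing model fit. *Sociol. Methods Res.* **21** 230–258.

[4] CALABI, E. (1958). An extension of E. Hopf's maximum principle with an application to Riemannian geometry. *Duke Math. J.* **25** 45–56.

[5] CHEN, Y., MOUSTAKI, I. and ZHANG, H. (2020). A note on likelihood ratio tests for models with latent variables. *Psychometrika* **85** 996–1012.

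[6] CHERNOFF, H. (1954). On the distribution of the likelihood ratio. *Ann. Math. Statist.* **25** 573–578.

[7] CONCORDET, D. (2026). Nonstandard likelihood-ratio limits under semidefinite rank constraints. arXiv:2607.13761.

[8] COX, G. (2022). Weak identification in low-dimensional factor models with one or two factors. arXiv:2211.00329.

[9] DRTON, M. (2009). Likelihood ratio tests and singularities. *Ann. Statist.* **37** 979–1012.

[10] DRTON, M. and WILLIAMS, B. (2011). Quantifying the failure of bootstrap likelihood ratio tests. *Biometrika* **98** 919–934.

[11] HAYASHI, K., BENTLER, P. M. and YUAN, K.-H. (2007). On the likelihood ratio test for the number of factors in exploratory factor analysis. *Struct. Equ. Model.* **14** 505–526.

[12] KLARTAG, B. (2017). Eldan's stochastic localization and tubular neighborhoods of complex-analytic sets. arXiv:1702.02315.

[13] MITCHELL, J. D., ALLMAN, E. S. and RHODES, J. A. (2019). Hypothesis testing near singularities and boundaries. *Electron. J. Stat.* **13** 2150–2193.

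[14] STURMA, N., DRTON, M. and LEUNG, D. (2024). Testing many constraints in possibly irregular models using incomplete U-statistics. *J. R. Stat. Soc. Ser. B* **86** 987–1012.

[15] THOMPSON, J. (2015). Brownian motion and the distance to a submanifold. arXiv:1505.07445.
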